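\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\hgt}{ht}

\title{The Limits of Submodular Compression:\\
Spectral Sparsifiers and Nearly Optimal Sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bao, Cai, Chen, He and Zhang recently proved that a sum of nonnegative submodular functions on $n$ elements has a cut sparsifier with $\wt O(n^2)$ terms. For cut sparsification, general submodular functions are therefore no harder than directed hypergraphs. We show that this fails for two stronger forms of compression.

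A \emph{spectral} sparsifier preserves the sum of the squared Lov\'asz extensions. We prove that $n^{3-o(1)}$ terms may be necessary, although $\wt O(n^2)$ suffice for directed hypergraphs. We also prove that $\wt O(n^{10/3}/\varepsilon^2)$ terms always suffice. For $p$-th powers the lower bound is $n^{p+1-o(1)}$, so near-quadratic sparsifiers do not exist for any $p>1$.

A \emph{sketch} is a bit string from which every value of a function can be approximated. We show that the best approximation factor of a polynomial-size sketch of a nonnegative submodular function is $n^{1-o(1)}$. The earlier bounds were $\wt\Omega(n^{1/3})$ and $O(n^2)$. Factor $O(n)$ is achieved in deterministic polynomial time, whereas factor $n^{1-\eta}$ requires $2^{n^{\Omega(\eta)}}$ bits. The lower bound also applies to learning from samples and queries.

Both lower bounds come from one construction. It turns a lattice of approximators, of the kind used in monotone circuit complexity, into a submodular function that can be made small on any chosen members of a very large family of sets and stays large on the others.
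\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Sparsification replaces a sum of many terms by a reweighted sum of a few. In its best known instances, a theorem about cuts was followed by a theorem about energies with almost the same bound. Graphs have cut sparsifiers of nearly linear size~\cite{BK96}, and spectral sparsifiers of that size as well~\cite{ST11,BSS12}. The same is true of hypergraphs~\cite{CKN20,KKTY21}. For directed hypergraphs both kinds of sparsifier have size $\wt\Theta(n^2)$~\cite{OST23}.

All these objects are sums of submodular functions. A function $f:2^V\to\R_{\ge0}$ on $V=[n]$ is \emph{submodular} if $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T$. We call a nonnegative submodular function \emph{normalized} if $f(\varnothing)=f(V)=0$. Improving a cubic bound of Kenneth and Krauthgamer~\cite{KK24}, Bao, Cai, Chen, He and Zhang~\cite{BCCHZ26} showed that any sum $\sum_{i=1}^mf_i$ of such functions is preserved on all sets, within $1\pm\varepsilon$, by $O(n^2\log n/\varepsilon^2)$ of its terms. This matches the lower bound for directed graphs up to a logarithm. It suggests that general submodular functions can be compressed about as well as directed cuts. We test this suggestion on two questions.

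The first concerns energies. The \emph{Lov\'asz extension} of a normalized $f$ and the \emph{energy} of $f_1,\dots,f_m$ are
\[
 \wh f(x)=\int_{-\infty}^{\infty}f(\{v:x_v>s\})\,ds,
 \qquad Q(x)=\sum_{i=1}^m\wh f_i(x)^2\qquad(x\in\R^n).
\]
This energy is the basis of the spectral theory of submodular hypergraphs~\cite{LM18,Yos19}. A \emph{spectral $\varepsilon$-sparsifier} is a vector $w\in\R^m_{\ge0}$ with
\begin{equation}\label{eq:spectral}
 \Bigl|\sum_iw_i\wh f_i(x)^2-Q(x)\Bigr|\le\varepsilon Q(x)\qquad\text{for all }x\in\R^n.
\end{equation}
Its size is its number of nonzero entries.

\begin{example}[Graphs and hypergraphs]
An edge $uv$ contributes $(x_u-x_v)^2$, so for a graph $Q$ is the Laplacian form. A hyperedge $e$ contributes $\max_{u,v\in e}(x_u-x_v)^2$. A directed hyperedge from $A$ to $B$ contributes $\max_{u\in A,v\in B}(x_u-x_v)_+^2$.
\end{example}

Our first question is whether the pattern above continues: \emph{does every submodular energy have a spectral sparsifier of size $\wt O(n^2)$?}

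The second question concerns storage. Each term of a sparsifier is still an arbitrary submodular function, so a sparsifier need not have a short description. An \emph{$\alpha$-sketch} of $f$ is a bit string from which a fixed decoder, given any $S$, computes a number in $[f(S),\alpha f(S)]$. Monotone and symmetric submodular functions have polynomial-size sketches with $\alpha=\wt O(\sqrt n)$~\cite{GHIM09,BHI12}. For general nonnegative submodular functions, the best bounds we know of are $\alpha\le n^2/4$~\cite{DDSSS13} and $\alpha=\wt\Omega(n^{1/3})$~\cite{BH18}. \emph{How well can a general submodular function be approximated with polynomially many bits?}

\subsection{Main results}

The answer to the first question is no, by a factor of almost $n$.

\begin{theorem}[Informal version of Theorems~\ref{thm:spectral-upper} and~\ref{thm:spectral-lower}]\label{thm:main1}
Some submodular energies have no spectral $\frac12$-sparsifier of size less than $n^{3-o(1)}$. Every submodular energy has a spectral $\varepsilon$-sparsifier of size $\wt O(n^{10/3}/\varepsilon^2)$.
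\end{theorem}

The lower bound uses only Boolean vectors $x$. It extends to $\sum_if_i(S)^p$ for every real $p\ge1$, where it gives $n^{p+1-o(1)}$. Thus the theorem of~\cite{BCCHZ26} fails for every exponent $p>1$.

For the second question we determine the exponent of the best factor, and the whole trade-off with space.

\begin{theorem}[Informal version of Theorems~\ref{thm:sketch-upper} and~\ref{thm:sketch-lower}]\label{thm:main2}
For $12\le\alpha\le12n$, every nonnegative submodular function has an $\alpha$-sketch consisting of $2^{O((n/\alpha)\log n)}$ numbers. For fixed $\eta>0$, large $n$ and $1\le\alpha\le n^{1-\eta}$, some such functions with values in $\{0,\dots,n\}$ require $2^{n^{1-\eta}/\alpha}$ bits. In particular, polynomial-size sketches achieve factor $O(n)$ and cannot achieve factor $n^{1-\eta}$.
\end{theorem}

The $O(n)$-sketch is the cut function of a directed hypergraph with $O(n^2)$ hyperedges, and it is found in deterministic polynomial time from a value oracle. The lower bound holds even for randomized sketches that answer one random query. Hence $n^{1-o(1)}$ is also the best factor for approximating a submodular function everywhere from polynomially many value queries, in the model of~\cite{GHIM09}. It is likewise the best factor for PMAC learning~\cite{BH18} from samples together with value queries.

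\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\hline
 & Cut sparsifier & Spectral sparsifier & Sketch factor\\
\hline
Directed hypergraphs & $\wt\Theta(n^2)$ & $\wt\Theta(n^2)$ & $1+\varepsilon$\\
General submodular & $\wt\Theta(n^2)$ & $n^{3-o(1)}$ to $\wt O(n^{10/3})$ & $n^{1-o(1)}$\\
\hline
\end{tabular}
\caption{Bounds for constant $\varepsilon$ and polynomial-size sketches. The first row follows from~\cite{OST23}. In the second row, the first entry is from~\cite{BCCHZ26} and the other two are proved here.}
\end{table}

\subsection{Techniques}

\begin{itemize}[leftmargin=*]
\item \textbf{Submodular functions from approximators.} Razborov's approximation method~\cite{Raz85} replaces union and intersection by operations on a restricted lattice, at the price of a small error per operation. We use a lattice of bounded height. Such a lattice carries a bounded, strictly submodular cost, and the slack in this cost pays for the errors. The result is an exactly submodular set function.
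\item \textbf{Balanced shares.} The spectral upper bound uses the prices and the positive chaining of~\cite{BCCHZ26}. We couple their $2n$ convex programs through a Euclidean norm, in the spirit of Lewis weights~\cite{CP15}, and bound the total sensitivity of the energy.
\item \textbf{Peeling by influence.} The sketch stores only prices and small block minima. Its decoder removes elements in decreasing order of influence and charges each interaction to the element removed first.
\end{itemize}

\subsection{Related work}

\paragraph{Spectral sparsification.}
Soma and Yoshida~\cite{SY19} introduced spectral sparsifiers for hypergraphs. Nearly linear size was reached in~\cite{KKTY21} and sharpened in~\cite{Lee23,JLS23,LZ26}. Oko, Sakaue and Tanigawa~\cite{OST23} obtained the near-quadratic bound for directed hypergraphs. Symmetric submodular energies are sums of squared seminorms, which are treated in~\cite{JLLS23}. For general submodular energies we know of no earlier lower bound beyond the quadratic one inherited from directed graphs.

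\paragraph{Sketching and learning.}
Goemans, Harvey, Iwata and Mirrokni~\cite{GHIM09} approximate a monotone submodular function by an ellipsoid, and Balcan, Harvey and Iwata~\cite{BHI12} do so for symmetric functions. Sketches of valuations are studied in~\cite{BDFKNR12}, and encodings of submodular hypergraphs in~\cite{KK24,KPS24}. Devanur et al.~\cite{DDSSS13} approximate any normalized function by a directed graph within $n^2/4$, and show that graphs cannot do better. The closest earlier lower bound is the $\wt\Omega(n^{1/3})$ of Balcan and Harvey~\cite{BH18}. Their functions are monotone, and no monotone or symmetric example can go beyond $\wt O(\sqrt n)$. We use their matroids, with constant parameters, as a gadget in Section~\ref{sec:cubic}.

\paragraph{The approximation method.}
The method originates in~\cite{Raz85,AB87}. Our lattice treats terms and clauses alike, as do the symmetric versions of Berg and Ulfberg~\cite{BU99} and Jukna~\cite{Juk99}. Razborov~\cite{Raz92} studied submodular functions as complexity measures. Here the connection runs the other way: a lower-bound method is used to build submodular functions.

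\subsection{Discussion}

\begin{enumerate}[leftmargin=*]
\item \textbf{The spectral exponent.} We do not close the gap between $3$ and $10/3$. Our proof gives size $\wt O(n^2\sqrt{\mathfrak S}/\varepsilon^2)$, where $\mathfrak S$ is the total sensitivity of the energy, and we show $\mathfrak S=O(n^{8/3})$. A bound of $n^{2+o(1)}$ on $\mathfrak S$, if true, would give the exponent $3$.
\item \textbf{Algorithms.} Our spectral upper bound is existential, since we do not compute the sensitivities. We also do not know whether factor $\wt O(n)$ can be learned in polynomial time from samples alone.
\item \textbf{Lower-order terms.} Is the best factor of a polynomial-size sketch $n/\operatorname{polylog}n$? The constants in our construction grow too quickly to decide this.
\end{enumerate}

\paragraph{Organization.}
Section~\ref{sec:overview} explains the proofs informally, and Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:spectral} and~\ref{sec:sketch} prove the upper bounds. Section~\ref{sec:lower} proves the lower bounds and can be read without those two sections.

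\section{Overview}\label{sec:overview}

\subsection{Planting small values}

Take two copies of a set $A$. Describe a query by the part $X$ of the first copy that it contains and the part $Y$ of the second copy that it omits. The function $\min\{|X|,|Y|\}$ is submodular. Given many sets $A_j\subseteq A$ of size $a$, we want to lower it to almost zero at the queries $X=Y=A_j$, for an arbitrary selection of indices $j$, and keep it near $a$ at the remaining ones.

Suppose first that the $A_j$ are pairwise almost disjoint. The intersection of two planted queries then has a tiny $X$, and their union has a tiny $Y$. Both already have small values, so the planted queries do not constrain each other. But a large almost disjoint family has $a\approx\sqrt n$.

To reach $a\approx n^{k/(k+1)}$ we ask only that every $k+1$ sets be almost disjoint. Now submodularity forces small values on many unions and intersections. On the first copy we describe each of these by a monotone DNF of width $k$ in the $A_j$, and on the second copy by a CNF of width $k$. Discarding a wider term or clause affects few elements. The resulting pairs of formulas form a lattice whose height depends only on $k$, however many sets are planted. We define $f$ as the minimum, over this lattice, of the distance from the query plus a cost that depends on height.

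\subsection{From small values to a cubic bound}

We use about $a^2$ classes of functions, one class for each $A_j$. A function of class $j$ has value about $a$ on the queries of its own class, and value $O(\log a)$ on the queries of every other class. After squaring, all other classes together contribute no more than class $j$ does. Inside a class we replace $|X|$ by $\Omega(a)$ different matroid rank functions, at least half of which must be kept. This gives about $a^2\cdot a$ terms.

\subsection{The upper bounds}

The prices of~\cite{BCCHZ26} give each element an influence on a query $S$, and the influences add up to at most $2f(S)$. The interaction of one element with all elements of smaller influence is at most $n$ times its own influence. Summing over the elements gives the $O(n)$-sketch.

For energies, we approximate $\wh f_i(x)$ using only the $\ell$ most influential coordinates of $x$. These take $\wt O(\ell)$ bits to describe. When $Q(x)=1$ the error is $O(\sigma_i/\ell)$, for a fixed vector $\sigma$ with $\|\sigma\|_2=O(n^2)$. The error in the square is $O(\sigma_i\sqrt{s_i}/\ell)$, where $s_i$ is the sensitivity of the $i$-th term. So we sample in proportion to $\sigma_i\sqrt{s_i}$.

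\section{Preliminaries}\label{sec:prelim}

We assume $n\ge2$ and write $\bar S=V\setminus S$. A maximum over the empty set is zero. Lowering $f(\varnothing)$ and $f(V)$ to zero preserves submodularity of a nonnegative function: for incomparable $S,T$ it can only decrease $f(S\cup T)+f(S\cap T)$. So normalization affects just these two queries.

\paragraph{Monotone functions.}
Let $h$ be monotone and submodular on $E$, with $h(\varnothing)=0$. For $y\in\R^E_{\ge0}$ put $\wh h(y)=\int_0^\infty h(\{v:y_v>s\})\,ds$. By the greedy algorithm, $\wh h$ is a maximum of finitely many linear forms with nonnegative coefficients. It depends only on the \emph{effective} coordinates, those with $h(\{v\})>0$. We use the following facts about the lexicographically optimal base of Fujishige~\cite{Fuj80}.

\begin{lemma}[{Prices; \cite[Lemmas 4.2 and 4.4, Claim 4.3]{BCCHZ26}}]\label{lem:prices}
Let $E'$ be the set of effective coordinates of $h$. The function $\wh h(y)-\sum_{v\in E'}\log y_v$ has a unique minimizer $y^*$ on $\R_{>0}^{E'}$. Define the \emph{prices} by $b_h(v)=1/y^*_v$ on $E'$ and $b_h(v)=0$ elsewhere.
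\begin{enumerate}[label=(\alph*)]
\item $\sum_vb_h(v)=h(E)$ and $\wh h(y^*)=|E'|$.
\item $h(D)\le|E|\max_{v\in D}b_h(v)$ for every $D\subseteq E$.
\item Let $g$ be monotone and submodular on $E_0\subseteq E$, with $g(\varnothing)=0$. If $h(D)-h(D')\le g(D)-g(D')$ whenever $D'\subseteq D\subseteq E_0$, then $b_h\le b_g$ on $E_0$.
\item The prices can be computed with $O(|E|^2)$ submodular minimizations.
\end{enumerate}
\end{lemma}

\paragraph{Block minima.}
For a normalized $f$ and disjoint $A,B\subseteq V$, let
\[
 f^\to(A,B)=\min\{f(T):A\subseteq T\subseteq V\setminus B\},
\]
the directed block min-cut function of~\cite{BCCHZ26}. It is monotone in each argument and vanishes when either argument is empty. Taking the union and intersection of two minimizers gives
\begin{equation}\label{eq:uncross}
 f^\to(A,B)+f^\to(A',B')\ge f^\to(A\cup A',B\cap B')+f^\to(A\cap A',B\cup B').
\end{equation}
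In particular $f^\to$ is submodular, and hence subadditive, in each argument. For $W\subseteq V$ put $f^W(S)=f^\to(S\cap W,W\setminus S)$. This is nondecreasing in $W$, with $f^\varnothing=0$ and $f^V=f$. For disjoint $W$ and $R$, subadditivity gives
\begin{equation}\label{eq:split}
 f^{W\cup R}(S)\le f^W(S)+f^R(S)+f^\to(S\cap W,R\setminus S)+f^\to(S\cap R,W\setminus S).
\end{equation}
The next lemma is the influence budget of~\cite{BCCHZ26}, with sets in place of single terminals.

\begin{lemma}\label{lem:budget}
Let $H=\sum_i\lambda_if_i^\to$ with $\lambda_i\ge0$ and $f_i$ normalized. Let $b^{C,+}$ and $b^{C,-}$ be the prices of $H(C,\cdot)$ and $H(\cdot,C)$ on $V\setminus C$. For every $S$, each of
\[
 \sum_{v\in\bar S}\max_{C\subseteq S}b^{C,+}(v)\qquad\text{and}\qquad
 \sum_{v\in S}\max_{C\subseteq\bar S}b^{C,-}(v)
\]
is at most $\sum_i\lambda_if_i(S)$.
\end{lemma}

\begin{proof}
For $C\subseteq S$ and $D'\subseteq D\subseteq\bar S$, inequality~\eqref{eq:uncross} gives $H(C,D)-H(C,D')\le H(S,D)-H(S,D')$. By Lemma~\ref{lem:prices}(c), $b^{C,+}\le b^{S,+}$ on $\bar S$. By (a), the entries of $b^{S,+}$ add up to $H(S,\bar S)=\sum_i\lambda_if_i(S)$. The second sum is symmetric.
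\end{proof}

\paragraph{Concentration.}
We use Bernstein's inequality in the following form.

\begin{lemma}[{\cite[Lemma 3.1]{BCCHZ26}}]\label{lem:bernstein}
Let $p_i>0$, $\Lambda>1$ and $\pi_i=\min\{1,\Lambda p_i\}$. Independently for each $i$, let $w_i=1/\pi_i$ with probability $\pi_i$ and $w_i=0$ otherwise. For $z\in\R^m_{\ge0}$, $0<\eta\le1$ and $\xi>0$, with probability at least $1-2e^{-\xi}$,
\[
 \Bigl|\sum_i(w_i-1)z_i\Bigr|\le\eta\sum_iz_i+\frac{\xi}{\eta\Lambda}\max_i\frac{z_i}{p_i}.
\]
\end{lemma}

\section{Spectral Sparsification of Submodular Functions}\label{sec:spectral}

\begin{theorem}\label{thm:spectral-upper}
Let $f_1,\dots,f_m$ be normalized and let $\varepsilon\in(0,1)$. There is a vector $w\ge0$ that satisfies~\eqref{eq:spectral} and has $O(\varepsilon^{-2}n^{10/3}\log n\log(n/\varepsilon))$ nonzero entries.
\end{theorem}

We discard the functions that vanish identically and assume that some remain. A \emph{terminal} is a pair $t=(u,+)$ or $t=(u,-)$ with $u\in V$. On $V\setminus\{u\}$ define
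\begin{align*}
 h_{i,(u,+)}(D)&=f_i^\to(\{u\},D), & d^{(u,+)}_v&=(x_u-x_v)_+,\\
 h_{i,(u,-)}(D)&=f_i^\to(D,\{u\}), & d^{(u,-)}_v&=(x_v-x_u)_+.
\end{align*}
The vectors $d^t$ depend on the query $x$. Write $S_s=\{v:x_v>s\}$ and $\wh f_i^W(x)=\int f_i^W(S_s)\,ds$. For $R\subseteq V$, a change of variable gives
\[
 \wh h_{i,(u,+)}(d^{(u,+)}\mathbf 1_R)=\int\mathbf 1[u\in S_s]\,f_i^\to(\{u\},R\setminus S_s)\,ds,
\]
where $d\mathbf 1_R$ is $d$ with its coordinates outside $R$ set to zero. The analogous formula holds for $(u,-)$. We obtain
\begin{align}
 \wh h_{i,t}(d^t)&\le\wh f_i(x),\label{eq:row}\\
 \wh f_i^W(x)&\le\sum_{u\in W}\wh h_{i,(u,+)}(d^{(u,+)}),\label{eq:head}\\
 0\le\wh f_i(x)-\wh f_i^W(x)&\le\sum_t\wh h_{i,t}(d^t\mathbf 1_{V\setminus W}).\label{eq:tail}
\end{align}
The first follows from monotonicity of $f_i^\to$ and the second from subadditivity. For the third, take $R=V\setminus W$ in~\eqref{eq:split}. Subadditivity then gives
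\[
 f_i(S)-f_i^W(S)\le\sum_{u\in S}f_i^\to(\{u\},R\setminus S)+\sum_{u\notin S}f_i^\to(S\cap R,\{u\}),
\]
and we integrate over the sets $S_s$.

\subsection{Balanced shares}

\begin{lemma}\label{lem:shares}
There is $\sigma\in\R^m_{>0}$ with $\|\sigma\|_2\le2n^2$ and the following property. For every $x$ there is an ordering of $V$ whose prefixes $W_\ell$, where $|W_\ell|=\ell$, satisfy
\[
 \wh f_i(x)-\wh f_i^{W_\ell}(x)\le\frac{2\sigma_i\sqrt{Q(x)}}{\ell+1}\qquad(i\in[m],\ 0\le\ell\le n).
\]
\end{lemma}

\begin{proof}
Let $E_t$ be the set of effective coordinates of $\sum_ih_{i,t}$. For $Y=(y^t)_t$ with $y^t\in\R_{>0}^{E_t}$, put $\sigma_i(Y)=\sum_t\wh h_{i,t}(y^t)$. Each $\sigma_i$ is convex and Lipschitz. It is positive, because by subadditivity a nonzero $f_i$ has $f_i^\to(\{u\},\{v\})>0$ for some $u,v$. Consider
\begin{equation}\label{eq:program}
 \|\sigma(Y)\|_2-\sum_t\sum_{v\in E_t}\log y^t_v.
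\end{equation}
All coordinates are effective, so $\|\sigma(Y)\|_2\ge c\|Y\|_1$ for some $c>0$. Hence~\eqref{eq:program} has compact sublevel sets and attains its minimum at some $Y^*=(y^t)_t$. Put $\sigma=\sigma(Y^*)$ and $\lambda=\sigma/\|\sigma\|_2$.

Near $Y^*$ we have $\|\sigma(Y)\|_2=\langle\lambda,\sigma(Y)\rangle+O(\|Y-Y^*\|^2)$. So replacing the norm in~\eqref{eq:program} by $\langle\lambda,\sigma(Y)\rangle$ does not change the directional derivatives at $Y^*$. The new objective is convex, and therefore $Y^*$ minimizes it. It also separates over the terminals. Thus $y^t$ is the minimizer of Lemma~\ref{lem:prices} for $\sum_i\lambda_ih_{i,t}$, whose effective coordinates are $E_t$ since $\lambda>0$. Let $b^t$ be the corresponding prices. By part (a) of that lemma,
\[
 \|\sigma\|_2=\langle\lambda,\sigma\rangle=\sum_t|E_t|\le2n^2.
\]

Given $x$, define the influence of $v$ by
\[
 I(v)=\max_{u\ne v}b^{(u,+)}(v)\,d_v^{(u,+)}+\max_{u\ne v}b^{(u,-)}(v)\,d_v^{(u,-)}.
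\]
Since $d_v^{(u,+)}=\int\mathbf 1[u\in S_s,\,v\notin S_s]\,ds$, the first maximum is at most $\int\mathbf 1[v\notin S_s]\max_{u\in S_s}b^{(u,+)}(v)\,ds$. The second is bounded in the same way. Lemma~\ref{lem:budget} and the Cauchy--Schwarz inequality give
\[
 \sum_vI(v)\le2\sum_i\lambda_i\wh f_i(x)\le2\sqrt{Q(x)}.
\]
Order $V$ by decreasing influence. Every $v\notin W_\ell$ has $I(v)\le\theta:=2\sqrt{Q(x)}/(\ell+1)$. Hence $d^t_v\le\theta y^t_v$ for all $v\in E_t\setminus W_\ell$. The right side of~\eqref{eq:tail} is then at most $\theta\sum_t\wh h_{i,t}(y^t)=\theta\sigma_i$.
\end{proof}

\subsection{Total sensitivity}

The \emph{sensitivity} of the $i$-th term is $s_i=\sup\{\wh f_i(x)^2:Q(x)=1\}$.

\begin{lemma}\label{lem:sensitivity}
$\sum_is_i=O(n^{8/3})$.
\end{lemma}

\begin{proof}
Fix $u$ and write $h_i=h_{i,(u,+)}$. Let
\[
 \rho_{i,u}=\sup_{y\ge0}\frac{\wh h_i(y)^2}{\sum_j\wh h_j(y)^2},
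\]
with $0/0=0$. We claim that $\sum_i\rho_{i,u}\le n$. Choose any $y^1,\dots,y^m\ge0$. For each $i$ there is a vector $a_i\ge0$ with $\langle a_i,y^i\rangle=\wh h_i(y^i)$ and $\langle a_i,y\rangle\le\wh h_i(y)$ for all $y\ge0$. The $i$-th ratio at $y^i$ is then at most $\langle a_i,y^i\rangle^2/\sum_j\langle a_j,y^i\rangle^2$. This is at most the $i$-th leverage score of the matrix with rows $a_j$. Leverage scores add up to the rank, which proves the claim.

Put $r_i=\sum_u\rho_{i,u}$, so that $\sum_ir_i\le n^2$. Let $Q(x)=1$. By~\eqref{eq:row}, $\sum_j\wh h_{j,(u,+)}(d^{(u,+)})^2\le1$ for each $u$. So~\eqref{eq:head} gives $\wh f_i^{W_\ell}(x)\le\sum_{u\in W_\ell}\sqrt{\rho_{i,u}}\le\sqrt{\ell r_i}$. With Lemma~\ref{lem:shares} we get $s_i\le2\ell r_i+8\sigma_i^2/\ell^2$. Therefore $\sum_is_i\le2\ell n^2+32n^4/\ell^2$. Take $\ell=\lceil n^{2/3}\rceil$.
\end{proof}

\subsection{Positive chaining and proof of Theorem~\ref{thm:spectral-upper}}

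\begin{proof}[Proof of Theorem~\ref{thm:spectral-upper}]
Put $p_i=\sigma_i\sqrt{s_i}>0$ and $P=\sum_ip_i$. By Lemmas~\ref{lem:shares} and~\ref{lem:sensitivity},
\[
 P\le\|\sigma\|_2\Bigl(\sum_is_i\Bigr)^{1/2}=O(n^{10/3}).
\]
The case $\ell=0$ of Lemma~\ref{lem:shares} gives $\sqrt{s_i}\le2\sigma_i$. Thus $s_i\le2p_i$, and $P\ge\frac12$ because $\sum_is_i\ge1$. Set
\[
 J=\lceil\log_2(n+1)\rceil,\quad\gamma=\frac{\varepsilon}{400JP},\quad
 L=2\ln\frac{2n^2}{\gamma}+3,\quad\Lambda=\frac{128JL}{\varepsilon^2},
\]
and sample $w$ as in Lemma~\ref{lem:bernstein}. Queries of energy zero are preserved exactly. By homogeneity it remains to consider $Q(x)=1$.

\smallskip\noindent\textbf{Step 1: increments.}
For $0\le j\le J$ let $W^{(j)}=W_{\min\{n,2^j-1\}}$ and $a_{i,j}=\wh f_i^{W^{(j)}}(x)$. Then $0=a_{i,0}\le\dots\le a_{i,J}=\wh f_i(x)\le\sqrt{s_i}$. The increments $z_{i,j}=a_{i,j}^2-a_{i,j-1}^2$ add up to $\wh f_i(x)^2$, and Lemma~\ref{lem:shares} gives
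\begin{equation}\label{eq:increment}
 0\le z_{i,j}\le2\sqrt{s_i}\cdot\frac{2\sigma_i}{2^{j-1}}=\frac{8p_i}{2^j}.
\end{equation}

\noindent\textbf{Step 2: nets.}
List $W=W^{(j)}$ in decreasing order of $x$. Let $T_r$ consist of its first $r$ elements, and let $\delta_r$ be the gap in $x$ between elements $r$ and $r+1$. Then $a_{i,j}=\sum_{r<|W|}\delta_rf_i^W(T_r)$. Put $\phi_r=\max_if_i^W(T_r)/\sqrt{s_i}$, which is determined by the list. Since $a_{i,j}\le\sqrt{s_i}$, each $\delta_r\phi_r$ lies in $[0,1]$.

The \emph{record} of $x$ at level $j$ consists of the list and the numbers $\delta_r\phi_r$, rounded down to multiples of $\gamma/n$. There are at most $(2n^2/\gamma)^{2^j}$ records. For two queries with the same record, the values $a_{i,j}$ differ by at most $\gamma\sqrt{s_i}$. Their squares then differ by at most $2\gamma s_i\le4\gamma p_i$.

For each pair of records at levels $j-1$ and $j$ that occurs, fix one query having this pair. We get at most $(2n^2/\gamma)^{2^{j+1}}$ increment vectors, chosen independently of $w$, and all satisfy~\eqref{eq:increment}. For every query, one of them, say $(z'_{i,j})_i$, has $|z_{i,j}-z'_{i,j}|\le8\gamma p_i$ for all $i$.

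\smallskip\noindent\textbf{Step 3: concentration.}
Apply Lemma~\ref{lem:bernstein} to each fixed vector of level $j$, with $\eta=\varepsilon/4$ and $\xi=2^jL$. The total failure probability is at most $\sum_{j\ge1}2e^{-3\cdot2^j}<0.01$. By Markov's inequality, with probability at least $0.8$ we have $\sum_iw_ip_i\le10P$ and at most $10\Lambda P$ nonzero weights. Fix an outcome in which all of these events hold. For every query and every $j$,
\[
 \Bigl|\sum_i(w_i-1)z_{i,j}\Bigr|
 \le\frac\varepsilon4\Bigl(\sum_iz_{i,j}+8\gamma P\Bigr)+\frac{32L}{\varepsilon\Lambda}+88\gamma P.
\]
Summing over $j$, the error is at most $\varepsilon/4+\varepsilon/4+90\gamma PJ<\varepsilon$. The size $10\Lambda P$ is as claimed.
\end{proof}

\section{Sketches of Submodular Functions}\label{sec:sketch}

\begin{theorem}\label{thm:sketch-upper}
Let $f$ be a submodular function with values in $\{0\}\cup[1,U]$, and let $\ell\in[n]$. Then $f$ has a $(12n/\ell)$-sketch of $n^{O(\ell)}\log\log(4U)$ bits. It can be built deterministically with $n^{O(\ell)}$ value queries and arithmetic operations, and decoded with $n^{O(\ell)}$ operations.
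\end{theorem}

\begin{proof}
Store $f(\varnothing)$ and $f(V)$ separately, and normalize $f$. Store the prices $b^{C,+}$ and $b^{C,-}$ of Lemma~\ref{lem:budget}, with $H=f^\to$, for all $|C|\le\ell$. Also store $f^\to(C,D)$ for all disjoint $C,D$ with $|C|+|D|\le\ell$. Each block minimum takes one submodular minimization, so Lemma~\ref{lem:prices}(d) gives the running time.

Given $S$, the decoder computes the influences
\[
 I(v)=\max_{C\subseteq S,\,|C|\le\ell}b^{C,+}(v)\quad(v\in\bar S),\qquad
 I(v)=\max_{C\subseteq\bar S,\,|C|\le\ell}b^{C,-}(v)\quad(v\in S).
\]
It sorts $V$ by decreasing influence and cuts the list into blocks $B_1,B_2,\dots$ of size $\ell$, the last possibly smaller. It returns
\[
 \wt f(S)=\sum_jf^{B_j}(S)+\frac{2n}{\ell}\sum_vI(v).
\]
By Lemma~\ref{lem:budget}, $\wt f(S)\le(\lceil n/\ell\rceil+4n/\ell)f(S)\le6(n/\ell)f(S)$.

For the other direction, let $R_j$ be the union of the blocks after $B_j$. Every element of $R_j$ has influence at most $\theta_j=\frac1\ell\sum_{v\in B_j}I(v)$. Apply Lemma~\ref{lem:prices}(b) to $f^\to(S\cap B_j,\cdot)$ and to $f^\to(\cdot,B_j\setminus S)$. This gives
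\[
 f^\to(S\cap B_j,R_j\setminus S)\le n\theta_j,\qquad f^\to(S\cap R_j,B_j\setminus S)\le n\theta_j.
\]
By~\eqref{eq:split}, $f^{B_j\cup R_j}(S)-f^{R_j}(S)\le f^{B_j}(S)+2n\theta_j$. Summing over $j$ yields $f(S)\le\wt f(S)$.

Finally, round every positive stored number up to a power of two. The last argument uses only upper bounds on the stored numbers, so it remains valid, and the factor $6$ becomes $12$. By Lemma~\ref{lem:prices}(a,b), positive prices lie in $[1/n,U]$. So each number takes $O(\log\log(4nU))$ bits.
\end{proof}

For $\ell=1$ the terms $f^{B_j}$ vanish. The function $S\mapsto\mathbf 1[v\notin S]\max_{u\in S}b^{\{u\},+}(v)$ is a nonnegative combination of fewer than $n$ directed hyperedges into $v$, one for each distinct price. The other half of $I(v)$ is symmetric. Hence $\wt f$ is the cut function of a directed hypergraph with at most $2n^2$ hyperedges.

\section{Lower Bounds}\label{sec:lower}

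\begin{theorem}\label{thm:sketch-lower}
Fix $\eta\in(0,1)$. For all large $n$ and all $1\le\alpha\le n^{1-\eta}$, there are a family of normalized functions $2^{[n]}\to\{0,\dots,n\}$ and a distribution $\mathcal D$ on sets with the following property. Suppose that a sketching scheme, possibly with shared randomness, returns a number in $[f(S),\alpha f(S)]$ with probability at least $2/3$ over its coins and $S\sim\mathcal D$, for each $f$ in the family. Then it uses at least $2^{n^{1-\eta}/\alpha}$ bits.
\end{theorem}

A learner that sees $N$ values of $f$, at samples from $\mathcal D$ or at sets of its choice, gives such a scheme with $N\lceil\log_2(n+1)\rceil$ bits: the sketch lists the values. This yields the query and learning bounds stated in the introduction.

\begin{theorem}\label{thm:spectral-lower}
Fix $p\ge1$ and $\eta>0$. For all large $n$ there are normalized $f_1,\dots,f_m$ on $[n]$ such that every $w\in\R^m_{\ge0}$ with
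\[
 \frac12\sum_if_i(S)^p\le\sum_iw_if_i(S)^p\le\frac32\sum_if_i(S)^p\qquad\text{for all }S\subseteq[n]
\]
has at least $n^{p+1-\eta}$ nonzero entries.
\end{theorem}

Since $\wh f(\mathbf 1_S)=f(S)$, the case $p=2$ is the lower bound of Theorem~\ref{thm:main1}.

Both theorems rest on the next proposition. For a finite set $A$, every subset of $A\times\{0,1\}$ has a unique expression as
\[
 S(X,Y)=(X\times\{0\})\cup((A\setminus Y)\times\{1\}),\qquad X,Y\subseteq A.
\]
For a set function $g$ we write $g(X\mid P)=g(X\cup P)-g(P)$.

\begin{proposition}[Planting]\label{prop:plant}
For each integer $k\ge1$ there is a constant $C_k$ with the following property. Let $(A_j)_{j\in\cB}$ be a finite family of subsets of $A$ in which any $k+1$ sets with distinct indices share at most $s$ elements, where $s\ge1$ is an integer. Let $g$ be a matroid rank function on $A$ that is additive on the subsets of every union of at most $2k^k$ of the $A_j$. Then there is a nonnegative integer-valued submodular function $f$ on $A\times\{0,1\}$ such that, for all $X,Y\subseteq A$:
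\begin{enumerate}[label=(\roman*)]
\item $f(S(X,Y))\le g(X)$;
\item $f(S(X,Y))\le C_ks$ if $X\cup Y\subseteq A_j$ for some $j\in\cB$;
\item $f(S(X,Y))\ge\min\{|Y|,\ \min_Pg(X\mid P)\}$, where $P$ ranges over the unions of at most $k^k$ of the $A_j$.
\end{enumerate}
\end{proposition}

The essential point is that $C_k$ does not depend on $|\cB|$.

\subsection{A lattice of approximators}

Let $\cZ$ be the collection of all subsets of $\cB$ of size at most $k$, including the empty set. For $\cF\subseteq\cZ$ define
\[
 \cF^\perp=\{Z\in\cZ:Z\cap Z'\ne\varnothing\text{ for all }Z'\in\cF\}.
\]
The map $\perp$ reverses inclusion and $\cF\subseteq\cF^{\perp\perp}$, so $\cF^{\perp\perp\perp}=\cF^\perp$. Let $\mathcal L$ consist of the families of the form $\cG^\perp$. It is closed under intersection, and $\perp$ is an order-reversing involution on it. Thus $\mathcal L$ is a lattice under inclusion, with
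\[
 \cF\wedge\cG=\cF\cap\cG,\qquad(\cF\vee\cG)^\perp=\cF^\perp\wedge\cG^\perp,\qquad(\cF\wedge\cG)^\perp=\cF^\perp\vee\cG^\perp.
\]
Its top is $\cZ$ and its bottom is the empty family $\cZ^\perp$. Each $\cF\in\mathcal L$ is closed under taking supersets within $\cZ$. Only the top has the empty set as a member, since that forces $\cF^\perp$ to be empty.

We read $\cF$ as a DNF in the sets $A_j$ and put
\[
 P(\cF)=\bigcup_{Z\in\cF}\ \bigcap_{j\in Z}A_j,
\]
where the empty intersection is $A$. The map $P$ is monotone. It sends the bottom to $\varnothing$ and the top to $A$.

\begin{claim}\label{clm:error}
Let $\cF,\cG\in\mathcal L$.
\begin{enumerate}[label=(\alph*)]
\item Unless $\cF$ is the top, $P(\cF)$ lies in a union of at most $k^k$ of the $A_j$.
\item $|(P(\cF)\cap P(\cG))\setminus P(\cF\wedge\cG)|\le k^{2k}s$.
\end{enumerate}
\end{claim}

\begin{proof}
We first show that $\cF$ has at most $k^k$ minimal members. Its members are the sets in $\cZ$ that meet every member of $\cF^\perp$. Grow a tree from the root $\varnothing$ as follows. If a node $Z$ has fewer than $k$ elements and misses some member of $\cF^\perp$, fix one such member $Z'$ and give $Z$ the children $Z\cup\{j\}$ for $j\in Z'$. The tree has at most $k^k$ leaves. Given a minimal member of $\cF$, we can walk down the tree while staying inside it, and the leaf we reach must equal it. This proves the bound.

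Only minimal members matter in the definition of $P(\cF)$. Unless $\cF$ is the top they are nonempty, and choosing one index from each proves (a).

An element of $P(\cF)\cap P(\cG)$ lies in $\bigcap_{j\in Z\cup Z'}A_j$ for some minimal $Z\in\cF$ and $Z'\in\cG$. If $|Z\cup Z'|\le k$, then $Z\cup Z'\in\cF\cap\cG$ and the element lies in $P(\cF\wedge\cG)$. Otherwise this intersection has at most $s$ elements. There are at most $k^{2k}$ pairs $(Z,Z')$, which proves (b).
\end{proof}

We bound the height of $\mathcal L$ by the skew form of Bollob\'as's theorem, due to Frankl~\cite{Fra82}. It states that if $Z_1,\dots,Z_r$ and $Z_1',\dots,Z_r'$ are sets of size $k$, with $Z_i\cap Z_i'=\varnothing$ for all $i$ and $Z_i\cap Z_j'\ne\varnothing$ for all $i<j$, then $r\le\binom{2k}k$. Padding with new elements extends it to sets of size at most $k$.

\begin{claim}\label{clm:cost}
Let $H=\binom{2k}k$ and $\Delta=2k^{2k}s$. There is a function $c:\mathcal L\to\{0,\dots,2^H\Delta\}$, zero at the bottom, such that all incomparable $\cF,\cG\in\mathcal L$ satisfy
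\[
 c(\cF\wedge\cG)+c(\cF\vee\cG)\le c(\cF)+c(\cG)-\Delta.
\]
\end{claim}

\begin{proof}
Let $\cF_0\subsetneq\dots\subsetneq\cF_r$ be a chain in $\mathcal L$, and pick $Z_i\in\cF_i\setminus\cF_{i-1}$. Since $\cF_{i-1}=\cF_{i-1}^{\perp\perp}$, some $Z_i'\in\cF_{i-1}^\perp$ is disjoint from $Z_i$. For $i<j$ we have $Z_i\in\cF_{j-1}$, so $Z_i$ meets $Z_j'$. Hence $r\le H$.

Let $\hgt(\cF)\le H$ be the largest number of steps in a chain from the bottom to $\cF$, and put $e(\cF)=2^{H-\hgt(\cF)}$. For incomparable $\cF$ and $\cG$, the meet is strictly below both. So $e(\cF\wedge\cG)\ge2\max\{e(\cF),e(\cG)\}\ge e(\cF)+e(\cG)$. Also $e(\cF\vee\cG)\ge1$. Thus $c=\Delta(2^H-e)$ has the required properties.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:plant}}

\begin{proof}[Proof of Proposition~\ref{prop:plant}]
Define
\[
 \Psi(X,Y,\cF)=g(X\mid P(\cF))+|Y\setminus P(\cF^\perp)|+c(\cF),\qquad
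 f(S(X,Y))=\min_{\cF\in\mathcal L}\Psi(X,Y,\cF).
\]
The values of $f$ are nonnegative integers.

\smallskip\noindent\textbf{Submodularity.}
The intersection of $S(X,Y)$ and $S(X',Y')$ is $S(X\cap X',Y\cup Y')$, and their union is $S(X\cup X',Y\cap Y')$. It therefore suffices to prove, for all $\cF,\cG\in\mathcal L$, that
\begin{equation}\label{eq:joint}
 \Psi(X\cap X',Y\cup Y',\cF\wedge\cG)+\Psi(X\cup X',Y\cap Y',\cF\vee\cG)\le\Psi(X,Y,\cF)+\Psi(X',Y',\cG).
\end{equation}
Write $P=P(\cF)$ and $P'=P(\cG)$. We have $g(P)+g(P')=g(P\cap P')+g(P\cup P')$. If $\cF$ and $\cG$ are comparable, this holds because $P$ and $P'$ are nested. Otherwise neither is the top, and it follows from Claim~\ref{clm:error}(a) and the additivity of $g$. Submodularity and monotonicity of $g$ give
\[
 g((X\cap X')\cup(P\cap P'))+g(X\cup X'\cup P\cup P')\le g(X\cup P)+g(X'\cup P').
\]
Subtracting the identity, we obtain
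\[
 g(X\cap X'\mid P\cap P')+g(X\cup X'\mid P\cup P')\le g(X\mid P)+g(X'\mid P').
\]
The quantity $g(X\mid P)$ does not increase when $P$ grows, and it increases by at most one when an element is removed from $P$. Now $P(\cF\vee\cG)\supseteq P\cup P'$. Also $P(\cF\wedge\cG)$ is obtained from $P\cap P'$ by removing at most $\delta$ elements, where $\delta=0$ for comparable $\cF,\cG$, and $\delta=\Delta/2$ otherwise by Claim~\ref{clm:error}(b). Therefore
\begin{equation}\label{eq:side}
 g(X\cap X'\mid P(\cF\wedge\cG))+g(X\cup X'\mid P(\cF\vee\cG))\le g(X\mid P(\cF))+g(X'\mid P(\cG))+\delta.
\end{equation}
Cardinality also satisfies the hypothesis on $g$. Apply~\eqref{eq:side} to it, with $Y,Y'$ and $\cF^\perp,\cG^\perp$. Since $\perp$ exchanges meets and joins and preserves comparability,
\[
 |(Y\cap Y')\setminus P((\cF\vee\cG)^\perp)|+|(Y\cup Y')\setminus P((\cF\wedge\cG)^\perp)|
 \le|Y\setminus P(\cF^\perp)|+|Y'\setminus P(\cG^\perp)|+\delta.
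\]
Finally, $c(\cF\wedge\cG)+c(\cF\vee\cG)\le c(\cF)+c(\cG)-2\delta$. This is trivial in the comparable case and is Claim~\ref{clm:cost} otherwise. The sum of these three inequalities is~\eqref{eq:joint}.

\smallskip\noindent\textbf{Values.}
At the bottom of $\mathcal L$ we have $\Psi=g(X)$, which gives (i). For (ii), take $\cF=\{\{j\}\}^\perp$, the family of all members of $\cZ$ containing $j$. The singleton $\{j\}$ belongs to both $\cF$ and $\cF^\perp$. So $P(\cF)$ and $P(\cF^\perp)$ both contain $A_j$, and $\Psi=c(\cF)\le C_ks$ with $C_k=2^{H+1}k^{2k}$. For (iii), the top gives $\Psi\ge|Y|$. For any other $\cF$, Claim~\ref{clm:error}(a) gives a union $P\supseteq P(\cF)$ of at most $k^k$ sets $A_j$, and $\Psi\ge g(X\mid P(\cF))\ge g(X\mid P)$.
\end{proof}

\subsection{The lower bound for sketches}

\begin{lemma}\label{lem:design}
Fix $k\ge1$ and $\gamma\in(0,1)$. Let $q$ be a large integer, $a=q^k$, and $r\in[a]$. There are $2^r$ subsets $A_j$ of a set $A$ of size $q^{k+1}$, each of size $a$, such that any two share at most $\gamma a$ elements and any $k+1$ share at most $s=(k+1)r+2$ elements.
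\end{lemma}

\begin{proof}
Let $A=[a]\times[q]$, and let the $A_j$ be the graphs of independent uniformly random maps $[a]\to[q]$. A given $k+1$ of the maps agree in at least $s$ places with probability at most $\binom asq^{-ks}\le1/s!\le2^{-s}$, since $s\ge4$. The union bound over $2^{(k+1)r}$ tuples is $1/4$. A given two agree in at least $\gamma a$ places with probability at most $2^aq^{-\gamma a}$. The union bound over pairs is at most $(8q^{-\gamma})^a<1/2$.
\end{proof}

In both applications we take $q=\lfloor(n/2)^{1/(k+1)}\rfloor$, so that $a=\Theta(n^{k/(k+1)})$. We extend the functions to $n$ elements by adding elements on which they do not depend, and then normalize them. None of the queries used below is empty or the whole ground set, so their values are unchanged.

\begin{proof}[Proof of Theorem~\ref{thm:sketch-lower}]
Choose $k$ with $1/(k+1)<\eta$, so that $n^{1-\eta}=o(a)$. Apply Lemma~\ref{lem:design} with $\gamma=1/(2k^k)$ and $r=\lceil n^{1-\eta}/\alpha\rceil+4$. Let $K=2^r$, and let $\mathcal D$ be uniform on the sets $S_j=S(A_j,A_j)$, $j\in[K]$. For each $\cB\subseteq[K]$, let $f_\cB$ be the function of Proposition~\ref{prop:plant} with $g(X)=|X|$. Its values are at most $n$ by (i). By (ii) and (iii),
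\[
 f_\cB(S_j)\le C_ks\quad(j\in\cB),\qquad f_\cB(S_j)\ge a-k^k\gamma a=a/2\quad(j\notin\cB).
\]
For large $n$ we have $\alpha C_ks=O(n^{1-\eta})<a/2$. So a correct answer to the query $S_j$ reveals whether $j\in\cB$.

Let $\cB$ be uniformly random. The sketch determines its $K$ independent bits with average error probability at most $1/3$. By Fano's inequality and concavity of the binary entropy $H_2$, its length is at least $(1-H_2(1/3))K>K/16\ge2^{n^{1-\eta}/\alpha}$.
\end{proof}

\subsection{The lower bound for spectral sparsifiers}\label{sec:cubic}

We need linearly many matroids whose ranks can be switched between high and low independently. The following is the construction of Balcan and Harvey~\cite{BH18} with constant parameters. We include a proof for this range.

\begin{lemma}\label{lem:gadget}
There is an absolute constant $\beta>0$ such that, for all large $a$, there is an integer $b\in[\beta a,a/21]$ with the following property. On a set of size $a$ there are matroid rank functions $g_1,\dots,g_b$ and subsets $X_T$, one for each $T\subseteq[b]$, such that
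\[
 g_i(X_T)=20b\ \text{ if }i\in T,\qquad g_i(X_T)\le b\ \text{ if }i\notin T,\qquad g_i(X)=|X|\ \text{ if }|X|\le b/2.
\]
\end{lemma}

\begin{proof}
Let $M=80\cdot2^{48}$ and $b=\lfloor a/(21M)\rfloor$. Take $21b$ disjoint blocks of size $M$. Each $X_T$ picks one element of every block, uniformly and independently. Among $t\le80$ given sets, each pick repeats an earlier one with conditional probability at most $80/M$. So at least $bt/2$ repeats occur with probability at most $2^{21bt}(80/M)^{bt/2}=2^{-3bt}$. There are at most $2^{bt}$ choices of $t$ sets, and $\sum_{t\ge1}4^{-bt}<1$. Hence we can fix the sets so that $X_\cJ:=\bigcup_{T\in\cJ}X_T$ satisfies
\begin{equation}\label{eq:expand}
 |X_\cJ|\ge20.5\,b\,|\cJ|\qquad\text{whenever }|\cJ|\le80.
\end{equation}
Put $G(X,\cJ)=|X\cup X_\cJ|-20b|\cJ|$. By~\eqref{eq:expand}, $G(X,\cJ)\ge b|\cJ|/2$ when $|\cJ|\le80$. Let $g_i(X)$ be the minimum of $20b$ and of all $G(X,\cJ)$, where $\cJ$ is a family of at most $40$ sets $T$, none containing $i$. This function is integer-valued and monotone, vanishes at $\varnothing$, and has marginals at most one.

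We check submodularity on $X,X'$. If $g_i(X)$ or $g_i(X')$ equals $20b$, it follows from monotonicity. Otherwise let $\cJ,\cJ'$ attain the two minima. Then
\[
 g_i(X)+g_i(X')\ge G(X\cap X',\cJ\cap\cJ')+G(X\cup X',\cJ\cup\cJ').
\]
The first term is at least $g_i(X\cap X')$. The second is at least $g_i(X\cup X')$: either $|\cJ\cup\cJ'|\le40$, or the term exceeds $20b$. So $g_i$ is a matroid rank function.

If $i\notin T$, the family $\{T\}$ gives $g_i(X_T)\le b$. If $i\in T$, then no admissible $\cJ$ contains $T$, and~\eqref{eq:expand} for $\cJ\cup\{T\}$ gives $G(X_T,\cJ)>20b$. Finally, the empty family gives the value $|X|$, and every other family gives at least $b/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral-lower}]
Choose $k$ with $(p+1)/(k+1)<\eta$. Apply Lemma~\ref{lem:design} with $\gamma=\beta/(4k^k)$ and $r=\lceil p\log_2a\rceil$. Put $D=C_ks=O(\log a)$, and let $b$ be as in Lemma~\ref{lem:gadget}. Keep $K=\lfloor(b/D)^p\rfloor\le2^r$ of the sets $A_j$. On each of them place a copy of the gadget, with rank functions $g_{j,i}$ and subsets $X_{j,T}\subseteq A_j$.

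For $j\in[K]$ and $i\in[b]$, apply Proposition~\ref{prop:plant} with $\cB=[K]\setminus\{j\}$ and $g(X)=g_{j,i}(X\cap A_j)$. A union of $2k^k$ of the other sets meets $A_j$ in at most $2k^k\gamma a\le b/2$ elements, so $g$ is additive on its subsets, as required. Call the resulting function $f_{j,i}$. On the queries $S_{j,T}=S(X_{j,T},A_j)$ we have
\begin{align*}
 19b\le f_{j,i}(S_{j,T})&\le20b &&\text{if }i\in T,\\
 f_{j,i}(S_{j,T})&\le b &&\text{if }i\notin T,\\
 f_{j',i}(S_{j,T})&\le D &&\text{if }j'\ne j.
\end{align*}
The upper bounds are (i) and (ii). The lower bound follows from (iii), because $|A_j|\ge21b$ and $g(X\mid P)\ge g(X)-|P\cap A_j|\ge g(X)-b/4$.

Let $w$ satisfy the hypothesis of the theorem for these $Kb$ functions, and put $\omega_j=\sum_iw_{j,i}$. We divide all sums by $b^p$ and use $K(D/b)^p\le1$. The query $S_{j,[b]}$ gives $19^p\omega_j\le\frac32(20^p+1)b$. Hence
\[
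 \omega_j\le\omega:=1.6\,(20/19)^p\,b\qquad\text{for every }j.
\]
Suppose that for some $j$ the set $T=\{i:w_{j,i}=0\}$ has at least $b/2$ elements. At $S_{j,T}$ the original sum is at least $19^pb/2$. The reweighted sum is at most $\omega+K(D/b)^p\omega\le2\omega$. So $19^p/4\le3.2\,(20/19)^p$, that is, $18.05^p\le12.8$. This is false for $p\ge1$.

Thus $w$ has at least $Kb/2=\Omega(a^{p+1}/\log^pa)$ nonzero entries. By the choice of $k$, this exceeds $n^{p+1-\eta}$ for large $n$.
\end{proof}

\end{document}
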